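\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\haus}{\mathscr H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Poincar\'e inequalities on singular spaces]{Poincar\'e inequalities on singular metric spaces with a fundamental class}
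\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the manifold hypothesis from Semmes' theorem on quantitative topology and Poincar\'e inequalities. An Ahlfors $n$-regular, linearly locally contractible space that is the support of a topological $n$-cycle is shown to be rectifiable and quasiconvex, and to support a $p$-Poincar\'e inequality for every $p>n$. Arbitrary branching is allowed, and neither manifold points nor curvature bounds are assumed. If the orientation is locally unique, the inequality holds with $p=1$. In general, it holds for a given $p>1$ exactly when $p$ exceeds the largest codimension of a locally separating set in a weak tangent. This threshold never lies strictly between $n-1$ and $n$. Finally, among finite complexes of pure dimension $n\ge3$, those on which Semmes' theorem holds unchanged are precisely the normal pseudomanifolds.
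\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Poincar\'e inequality is the basic requirement for first-order calculus on a metric measure space \cite{HK,Ch,HKST}. It forces the space to contain many rectifiable curves, and in most examples these curves are supplied by a curvature bound, by a group structure or by an explicit construction. Semmes \cite{Se} discovered that topology can supply them as well: a complete, Ahlfors $n$-regular, linearly locally contractible, oriented $n$-manifold supports a $1$-Poincar\'e inequality. His proof rests on the fact that a connected manifold has only one top-dimensional cycle, up to multiples. So does the proof by metric currents due to Basso--Marti--Wenger \cite{BMW}.

Cavallucci--Marti--Mondino--Perales \cite{CMMP} recently obtained a local $1$-Poincar\'e inequality for a class of spaces that need not be homology manifolds. Their spaces are purely $n$-dimensional, geodesically complete, have curvature bounded above, and are locally uniquely orientable. This raises the question of how much topology Semmes' phenomenon needs, and what remains of it when the space branches.

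We show that the \emph{existence} of a top-dimensional cycle already produces a Poincar\'e inequality. Uniqueness affects only the exponent, which we determine. Curvature plays no role.

\subsection{Spaces with a fundamental class}

Fix an integer $n\ge2$ and a field $\F$. For $A\subseteq X$ we write $H_n(X|A)$ for the singular homology group $H_n(X,X\setminus A;\F)$. If $z\in H_n(X|A)$ and $x\in A$, then $z_x$ denotes the image of $z$ in $H_n(X|\{x\})$.

\begin{definition}\label{def:adm}
Let $X$ be a proper, connected metric space with more than one point. We call $X$ \emph{admissible} if there is $L\ge1$ such that, with $R:=\diam(X)/L\in(0,\infty]$, the following hold for every $x\in X$.
\begin{enumerate}
\item[(A1)] $\haus^n(B(x,r))\le Lr^n$ for all $r>0$.
\item[(A2)] For $0<r<R$, the ball $B(x,r)$ is contractible in $B(x,Lr)$.
\item[(A3)] For $0<r<R$, there is $z\in H_n(X|B(x,r))$ with $z_x\ne0$.
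\end{enumerate}
\end{definition}

Condition (A2) is linear local contractibility. Condition (A3) holds for every compatible metric as soon as $X$ has a \emph{fundamental class}, meaning a locally finite $n$-cycle whose local class is non-zero at every point. Manifolds without boundary have one over $\F_2$, and so do pseudomanifolds. Condition (A3) also holds on any finite $n$-complex covered by supports of simplicial $n$-cycles, however they meet. It cannot be omitted: the arc $([0,1],|\cdot|^{1/n})$ satisfies (A1) and (A2) and has no non-constant rectifiable curve.

\begin{theorem}[Poincar\'e inequality from a fundamental class]\label{thm:A}
Let $X$ be admissible. Then:
\begin{enumerate}
\item[(i)] $X$ is Ahlfors $n$-regular and $n$-rectifiable;
\item[(ii)] every open set $E$ with $\haus^n(E)<c\,(\diam X)^n$ satisfies
\[
\haus^n(E)^{\frac{n-1}{n}}\le C\,\haus^{n-1}(\partial E);
\]
\item[(iii)] $X$ is quasiconvex, and $(X,\haus^n)$ supports a $p$-Poincar\'e inequality for every $p>n$.
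\end{enumerate}
All constants depend only on $n$, $L$ and $p$.
\end{theorem}

Two copies of $\R^n$ joined at a point show that the range $p>n$ is optimal. For manifolds, rectifiability was proved by David \cite{Da} and in \cite{BMW}. Particular non-manifold spaces with a Poincar\'e inequality were constructed in \cite{HK,HH}. Theorem~\ref{thm:A} assumes no decomposition into pieces on which the inequality is already known.

The proof does not use currents, and there is a reason for this. A compact admissible space may carry no non-zero integral $n$-cycle at all; see Example~\ref{ex:telescope}. We work with singular chains instead. We cut a cycle along a set of small $(n-1)$-dimensional measure and close it up again away from one or two prescribed points. Factoring through a nerve in this way goes back to Gromov's filling radius estimates \cite{Gr}, and was used in metric manifolds by Semmes \cite{Se} and Kinneberg \cite{Ki}. In our setting it shows that a function with small gradient is close to one of \emph{boundedly many} constants. The Poincar\'e inequality then becomes the question of whether these constants can differ.

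\subsection{Local uniqueness of orientation}

We call an admissible space \emph{locally uniquely orientable} if every point has an open neighbourhood $U$ and a class $\zeta\in H_n(X|U)$ such that $\zeta_y$ spans $H_n(X|\{y\})$ for all $y\in U$. This is a version in singular homology of the notion introduced in \cite{CMMP}.

\begin{theorem}[The exponent one]\label{thm:B}
A locally uniquely orientable admissible space supports a $1$-Poincar\'e inequality, with constants depending only on $n$ and $L$.
\end{theorem}

For manifolds this is Semmes' theorem. The proof is local and also recovers \cite[Theorem 1.3]{CMMP}; see Remark~\ref{rem:GCBA}.

\subsection{The range of exponents}

Let $X$ be proper and Ahlfors $n$-regular. A \emph{weak tangent} of $X$ is a pointed Gromov--Hausdorff limit of spaces $(X,d/r_i,x_i)$, where $x_i\in X$ and the $r_i\le\diam X$ are positive real numbers. We do not require $r_i\to0$, so rescalings of $X$ itself are included. A set $S$ \emph{locally separates} a space $Y$ if it is a relatively closed subset of a connected open set $U\subseteq Y$ and $U\setminus S$ is disconnected. If $S$ is a point, it is a \emph{local cut point}. We put
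\[
\sep(X):=\inf\{\dim_H S:\ S\text{ locally separates a weak tangent of }X\}.
\]

\begin{theorem}[The critical exponent]\label{thm:C}
Let $X$ be admissible and let $p>1$. Then $X$ supports a $p$-Poincar\'e inequality if and only if
\[
p>n-\sep(X).
\]
Moreover, $\sep(X)\in\{0\}\cup[1,n-1]$, and $\sep(X)=0$ if and only if some weak tangent of $X$ has a local cut point.
\end{theorem}

For these spaces the $n$-Poincar\'e inequality is equivalent to the Loewner property of Heinonen--Koskela \cite{HK}, which underlies the theory of quasiconformal maps. Thus an admissible space is Loewner exactly when its weak tangents have no local cut points. In that case it supports the $p$-Poincar\'e inequality for every $p>n-1$. By comparison, the general theorem of Keith--Zhong \cite{KZ} lowers the exponent by an amount that may be arbitrarily small.

Caputo--Cavallucci \cite{CC} characterized the $1$-Poincar\'e inequality in general doubling spaces by uniform lower bounds on weighted energies of separating sets. The criterion in Theorem~\ref{thm:C} involves only Hausdorff dimension. It does not decide the endpoint $p=1$ when $\sep(X)=n-1$.

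\subsection{Polyhedra}

Finally, we fix the topology and let the metric vary. Let $P$ be a connected finite simplicial complex of pure dimension $n$. By a \emph{Semmes metric} on $P$ we mean an Ahlfors $n$-regular, linearly locally contractible metric that induces its topology. The simplicial length metric is an example, but a Semmes metric need have no quantitative relation to it. Recall that $P$ is a \emph{normal pseudomanifold} if each $(n-1)$-simplex lies in exactly two $n$-simplices and each simplex of dimension at most $n-2$ has connected link.

\begin{theorem}[The scope of Semmes' theorem]\label{thm:D}
Let $P$ be as above.
\begin{enumerate}
\item[(i)] Let $n\ge3$. Then every Semmes metric on $P$ supports a $1$-Poincar\'e inequality if and only if $P$ is a normal pseudomanifold.
\item[(ii)] Suppose that every $n$-simplex occurs in some simplicial $n$-cycle over $\F$. If $P$ has no local cut points, every Semmes metric on $P$ supports a $p$-Poincar\'e inequality for all $p>n-1$. Otherwise, no Semmes metric on $P$ supports an $n$-Poincar\'e inequality.
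\end{enumerate}
\end{theorem}

For $n\ge3$, the range $p>n-1$ in (ii) is optimal whenever some $(n-1)$-simplex lies in three or more $n$-simplices; see Lemma~\ref{lem:cusp}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} lists the results we quote. Section~\ref{sec:cut} contains the topological argument. Section~\ref{sec:PI} turns it into two pointwise inequalities and proves Theorems~\ref{thm:A} and~\ref{thm:B}. Theorems~\ref{thm:C} and~\ref{thm:D} are proved in Sections~\ref{sec:exp} and~\ref{sec:poly}.

\section{Preliminaries}\label{sec:prelim}

We write $\mu=\haus^n$. The open and closed balls are $B(x,r)$ and $\overline B(x,r)$, and $\lambda B(x,r)=B(x,\lambda r)$. Unless stated otherwise, $X$ is admissible, and $c,C$ are positive constants that depend only on $n$, $L$ and $p$.

\subsection{Poincar\'e inequalities}

The slope of a Lipschitz function $u$ is
\[
|\nabla u|(x)=\limsup_{y\to x}\frac{|u(y)-u(x)|}{d(x,y)}.
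\]
A metric measure space supports a \emph{$p$-Poincar\'e inequality} if there are $C_P,\lambda\ge1$ such that
\begin{equation}\label{eq:PI}
\fint_B|u-u_B|\,d\mu\le C_P\,r\Big(\fint_{\lambda B}|\nabla u|^p\,d\mu\Big)^{1/p}
\end{equation}
for all Lipschitz $u$ and all balls $B=B(x,r)$. Here $u_B$ is the mean of $u$ on $B$. For complete spaces with a doubling measure we use the following facts.
\begin{itemize}
\item This definition agrees with the one by upper gradients, and it implies quasiconvexity with a controlled constant \cite[Chapter 8]{HKST}.
\item An inequality with uniform constants, on uniformly doubling spaces, passes to pointed measured Gromov--Hausdorff limits \cite{Ch,Ke}.
\item A $p$-Poincar\'e inequality with $p>1$ implies a $q$-Poincar\'e inequality for some $q\in[1,p)$ \cite{KZ}.
\end{itemize}
In a bounded, connected, Ahlfors regular space it suffices to check \eqref{eq:PI} for $r\le\kappa\diam X$, with any fixed $\kappa>0$. Indeed, the space is covered by boundedly many balls of radius $\kappa\diam(X)/3$. Their intersection graph is connected, and one compares means along it.

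\subsection{Coarea and potentials}

For Lipschitz $u\colon X\to\R$ and Borel $f\ge0$ we have
\begin{equation}\label{eq:coarea}
\int_\R^*\int_{\{u=t\}}f\,d\haus^{n-1}\,dt\le C\int_X f\,|\nabla u|\,d\mu .
\end{equation}
To see this, fix $\eta>0$ and split $X$ into countably many Borel sets, on each of which $u$ is Lipschitz with constant at most $\eta+\inf|\nabla u|$. Eilenberg's inequality \cite{EH}, applied on each piece, gives \eqref{eq:coarea} for indicators of bounded Borel sets as $\eta\to0$. Any $f$ is a countable positive combination of these.

We set
\[
I_ru(x):=\int_{B(x,r)}\frac{|\nabla u|(y)}{d(x,y)^{n-1}}\,d\mu(y).
\]
Condition (A1), together with Fubini's theorem or H\"older's inequality on dyadic annuli, gives
\begin{align}
\int_{B(x,s)}I_ru\,d\mu&\le Cr\int_{B(x,s+r)}|\nabla u|\,d\mu,\label{eq:fubini}\\
I_ru(x)&\le C\sum_{k\ge0}r_k^{1-n/p}\Big(\int_{B(x,r_k)}|\nabla u|^p\,d\mu\Big)^{1/p},\qquad r_k=2^{-k}r.\label{eq:holder}
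\end{align}

\subsection{Width and perturbations}

The following theorem was proved by Liokumovich--Lishak--Nabutovsky--Rotman \cite{LLNR} and Papasoglu \cite{Pa}, after Guth \cite{Gu} had treated Riemannian manifolds. They state it for Hausdorff content and Urysohn width, which implies this form.

\begin{theorem}\label{thm:width}
There is $\eps_n>0$ with the following property. Let $S$ be a compact metric space and $t>0$. If every ball of radius $t$ in $S$ has $\haus^{n-1}$-measure at most $\eps_nt^{n-1}$, then $S$ has a finite open cover of multiplicity at most $n-1$ by sets of diameter at most $t$.
\end{theorem}

The next result is needed only for rectifiability.

\begin{theorem}[Bate \cite{Ba}]\label{thm:bate}
Let $A$ be a purely $n$-unrectifiable subset of a complete metric space, with finite $\haus^n$-measure and positive lower $n$-density almost everywhere. Then every bounded $1$-Lipschitz map from that space to $\R^m$ is a uniform limit of $1$-Lipschitz maps $G$ with $\haus^n(G(A))=0$.
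\end{theorem}

\subsection{Local homology}\label{sec:lochom}

Let $U$ be open and $z\in H_n(X|U)$. Since singular chains have compact support, the set $\{y\in U:z_y=0\}$ is open. If $\Sigma\subseteq U$ is a connected open set that is an $n$-manifold, then $z_y$ vanishes either for all $y\in\Sigma$ or for none. By (A2), for $r<R$ every reduced singular cycle in $B(x,r)$ bounds in $B(x,Lr)$.

\section{Cutting cycles along narrow sets}\label{sec:cut}

The goal of this section is to show that a cycle can be cut along any set whose $(n-1)$-dimensional density ratios at certain points are small. Throughout, $Z\subseteq X$ is finite and non-empty, and $\rho=\dist(\cdot,Z)$.

\subsection{Narrow sets}

\begin{definition}
A compact set $S\subseteq X\setminus Z$ is \emph{$\delta$-narrow around $Z$} if it has a finite cover by relatively open sets $W_i$, of multiplicity at most $n-1$, such that $\diam W_i\le\delta\rho(a)$ for all $a\in W_i$.
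\end{definition}

We obtain such covers by applying Theorem~\ref{thm:width} after a change of metric. A similar device appears in \cite{CMS}.

\begin{lemma}\label{lem:narrow}
For $\delta\in(0,1)$ there is $\eps=\eps(n,\delta)>0$ such that a compact set $S\subseteq X\setminus Z$ is $\delta$-narrow around $Z$ whenever
\[
\haus^{n-1}(S\cap B(w,s))\le\eps s^{n-1}\qquad\text{for all }w\in Z,\ s>0.
\]
\end{lemma}

\begin{proof}
On $S$ consider the distance ratio metric
\[
j(a,b)=\log\Big(1+\frac{d(a,b)}{\min\{\rho(a),\rho(b)\}}\Big).
\]
It satisfies the triangle inequality because $\rho(b)\le\rho(a)+d(a,b)$ gives
\[
1+\frac{d(a,b')}{\rho(a)}\le\Big(1+\frac{d(a,b)}{\rho(a)}\Big)\Big(1+\frac{d(b,b')}{\rho(b)}\Big),
\]
and it induces the given topology.

Put $t=\delta/4$. The $j$-ball of radius $t$ about $a$ lies in $B(a,\rho(a)/2)$, where $j\le2d/\rho(a)$. The latter ball lies in $B(w,2\rho(a))$ for some $w\in Z$. So the $(n-1)$-dimensional measure of the $j$-ball, computed with $j$, is at most $4^{n-1}\eps$. For small $\eps$, Theorem~\ref{thm:width} gives a cover of multiplicity at most $n-1$ by sets $W_i$ of $j$-diameter at most $t$. For $a,b\in W_i$ we have $d(a,b)\le2t\rho(a)$, and hence $\diam W_i\le\delta\rho(a)$.
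\end{proof}

\subsection{The cutting lemma}

\begin{lemma}\label{lem:cut}
There is $\delta_0=\delta_0(n,L)\in(0,1)$ with the following property. Let $5r<R$ and $x\in Z\subseteq B(x,r)$. Let $E$ be an open set such that $S:=\partial E\cap\overline B(x,4r)$ is $\delta_0$-narrow around $Z$. Then for each $z\in H_n(X|B(x,5r))$ there is $z'\in H_n(X|B(x,r))$ with
\[
z'_w=z_w\quad\text{for }w\in Z\cap E,\qquad z'_w=0\quad\text{for }w\in Z\setminus E.
\]
If $E\subseteq B(x,r)$, then $z'$ is represented by a cycle in $B(x,2r)$.
\end{lemma}

\begin{proof}
Let $\{W_i\}$ be the given cover of $S$. Choose $\eta\in(0,r/10)$ so small that:
\begin{itemize}
\item $10\eta\le\delta_0\rho$ on $S$;
\item each set $S\cap B(a,4\eta)$ with $a\in S$ lies in some $W_i$;
\item $\dist(w,\overline E)>\eta$ for $w\in Z\setminus E$.
\end{itemize}

\emph{Step 1: cutting.} Represent $z$ by a chain $\alpha$ whose boundary lies outside $B(x,5r)$. After subdivision, all its simplices have diameter less than $\eta$. Put $K=\overline E\cap\overline B(x,4r)$, and let $\alpha_E$ be the sum of the terms of $\alpha$ that meet $K$.

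A simplex $\tau$ occurring in $\partial\alpha_E$ lies in $B(x,5r)$, so it does not occur in $\partial\alpha$. It is therefore a face both of a simplex that meets $K$ and of one that misses $K$. The first of these meets $\partial K$, and
\[
\partial K\subseteq S\cup\big(\overline E\cap\{d(x,\cdot)=4r\}\big).
\]
Hence $\partial\alpha_E=b+b'$, where $b$ lies in the $\eta$-neighbourhood of $S$ and $b'$ lies outside $B(x,4r-\eta)$. The chain $\partial b=-\partial b'$ also lies outside this ball. If $E\subseteq B(x,r)$, we take $b'=0$.

\emph{Step 2: passing through the nerve.} Let $\mathcal C$ be the chain complex generated by the simplices of $b$ and all their faces. Let $\mathcal N$ be the nerve of $\{W_i\}$, which has dimension at most $n-2$. For each vertex $v$ of $\mathcal C$ choose a nearest point $\hat v\in S$ and an index $i(v)$ with $S\cap B(\hat v,4\eta)\subseteq W_{i(v)}$. If a simplex $\tau$ of $\mathcal C$ has vertices $v_0,\dots,v_k$, then $\hat v_0\in W_{i(v_l)}$ for all $l$. Thus
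\[
\pi(\tau)=[i(v_0),\dots,i(v_k)]
\]
defines a chain map from $\mathcal C$ to the oriented simplicial chains of $\mathcal N$, where a simplex with a repeated vertex is zero. Since $b$ has degree $n-1$, we have $\pi b=0$.

We next define a chain map $\psi$ from the oriented chains of $\mathcal N$ to the singular chains of $X$. For a simplex $\sigma$ of $\mathcal N$ write $W_\sigma=\bigcap_{i\in\sigma}W_i$. We require that, for each $k$-simplex $\sigma$,
\begin{equation}\label{eq:psi}
\psi(\sigma)\ \text{lies in}\ B(a,A_k\delta_0\rho(a))\quad\text{for all }a\in W_\sigma,
\end{equation}
where $A_0=2$ and $A_k=2LA_{k-1}+1$. Send the vertex $i$ to a point of $W_i$. Given a $k$-simplex $\sigma$, fix $a\in W_\sigma$. By induction $\psi(\partial\sigma)$ is a reduced cycle in $B(a,A_{k-1}\delta_0\rho(a))$. Let $\psi(\sigma)$ be a filling of it in the $L$ times larger ball. Any other $a'\in W_\sigma$ has $d(a,a')\le\delta_0\rho(a')$ and $\rho(a)\le2\rho(a')$, so \eqref{eq:psi} holds.

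By \eqref{eq:psi} and the choice of $\eta$, both $\tau$ and $\psi\pi\tau$ lie in $B(v,C\delta_0\rho(v))$ for each vertex $v$ of a simplex $\tau$ of $\mathcal C$. Also, the values of $\rho$ at the vertices of $\tau$ agree up to a factor of $2$. By induction on the dimension of $\tau$, let $h\tau$ be a filling, given by (A2), of the reduced cycle $\psi\pi\tau-\tau-h\partial\tau$. This yields a linear map $h$ with
\[
\partial h+h\partial=\psi\pi-\mathrm{id},
\]
such that $h\tau$ lies in $B(v,C\delta_0\rho(v))$ for each vertex $v$ of $\tau$. Each induction has at most $n$ steps, so $C$ depends only on $n$ and $L$. Fix $\delta_0$ so that $C\delta_0\le1/10$ for all these constants. As $\rho\le5r$ at the centres of the balls used, their radii are less than $R$, and (A2) was applicable.

\emph{Step 3: closing up.} Put $\alpha'=\alpha_E+hb$. Since $\pi b=0$,
\[
\partial\alpha'=b'-h\partial b .
\]
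This chain lies outside $B(x,3r)$, so $\alpha'$ defines a class $z'\in H_n(X|B(x,r))$. The chain $hb$ avoids $Z$. If $w\in Z\cap E$, then $\alpha-\alpha_E$ avoids $w$, so $z'_w=z_w$. If $w\in Z\setminus E$, then $\alpha_E$ avoids $w$, so $z'_w=0$. Finally, if $E\subseteq B(x,r)$, then $b'=0$ and $\partial b=0$, and $\alpha'$ is a cycle in $B(x,2r)$.
\end{proof}

\begin{corollary}\label{cor:nonarrow}
Let $5r<R$ and let $U\subseteq B(x,r)$ be an open neighbourhood of $x$. Then $\partial U$ is not $\delta_0$-narrow around $\{x\}$.
\end{corollary}

\begin{proof}
By (A3) there is $z\in H_n(X|B(x,5r))$ with $z_x\neq0$. If $\partial U$ were $\delta_0$-narrow, $z_x$ would be represented by a cycle in $B(x,2r)$. Such a cycle bounds in $X$ by (A2), so $z_x=0$.
\end{proof}

\subsection{Lower bounds for boundaries}

For a set $S$ let
\[
\Theta_r(S,x):=\sup_{0<s\le r}\frac{\haus^{n-1}(S\cap B(x,s))}{s^{n-1}} .
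\]

\begin{definition}
The point $x$ is \emph{$r$-linked} to $y\in B(x,r)$ if every $z\in H_n(X|B(x,r))$ with $z_x\ne0$ also has $z_y\neq0$.
\end{definition}

\begin{proposition}\label{prop:sets}
There are $\eps_0,c_0>0$, depending only on $n$ and $L$, such that the following hold whenever $E$ is open, $x\in E$ and $5r<R$.
\begin{enumerate}
\item[(a)] If $\Theta_r(\partial E,x)\le\eps_0$, then $\mu(E\cap B(x,r))\ge c_0r^n$.
\item[(b)] If $x$ is $r$-linked to $y\notin\overline E$, then $\Theta_{5r}(\partial E,x)+\Theta_{5r}(\partial E,y)>\eps_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eps_0=\eps(n,\delta_0)/2$, with $\eps$ from Lemma~\ref{lem:narrow}.

(a) Suppose that $\mu(E\cap B(x,r))<c_0r^n$. If $c_0$ is small, \eqref{eq:coarea} gives $t\in(r/2,r)$ such that $T=E\cap\{d(x,\cdot)=t\}$ has $\haus^{n-1}(T)\le\eps_0(r/2)^{n-1}$. The boundary of $U=E\cap B(x,t)$ lies in $(\partial E\cap B(x,r))\cup T$. Thus $\haus^{n-1}(\partial U\cap B(x,s))\le2\eps_0s^{n-1}$ for all $s>0$. Lemma~\ref{lem:narrow} now contradicts Corollary~\ref{cor:nonarrow}.

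(b) The set $S=\partial E\cap\overline B(x,4r)$ lies in both $B(x,5r)$ and $B(y,5r)$. If the claim fails, Lemma~\ref{lem:narrow} shows that $S$ is $\delta_0$-narrow around $\{x,y\}$. Apply Lemma~\ref{lem:cut} to a class with $z_x\ne0$. We get $z'\in H_n(X|B(x,r))$ with $z'_x\ne0$ and $z'_y=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(i) and (ii)]
Proposition~\ref{prop:sets}(a) with $E=X$ gives $\mu(B(x,r))\ge c_0r^n$ for $5r<R$. Together with (A1), this proves Ahlfors regularity.

Let $E$ be as in (ii), with $c=c_0(5L)^{-n}$. There is $r<R/5$ with $\mu(E)<c_0r^n$, so $\Theta_r(\partial E,x)>\eps_0$ for all $x\in E$. The $5r$-covering lemma gives disjoint balls $B_i=B(x_i,s_i)$ such that the balls $5B_i$ cover $E$ and $\haus^{n-1}(\partial E\cap B_i)>\eps_0s_i^{n-1}$. Therefore
\[
\mu(E)\le C\sum_is_i^n\le C\Big(\sum_is_i^{n-1}\Big)^{\frac n{n-1}}\le C\,\haus^{n-1}(\partial E)^{\frac n{n-1}} .
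\]

For rectifiability we use Theorem~\ref{thm:bate}, as was done for manifolds in \cite{BMW}. Suppose that a purely $n$-unrectifiable Borel set $A$ has positive measure. Since $\mu$ is doubling, almost every point of $A$ is a density point; let $x$ be one. Put $\beta=\delta_0/20$ and $K=\overline B(x,r)$, with $r$ small. Take a $\beta r$-net $a_1=x,a_2,\dots,a_m$ in $K$ with $m\le C$. The map $F=(d(\cdot,a_i))_{i\le m}$ is $\sqrt m$-Lipschitz and satisfies $d(a,b)\le|F(a)-F(b)|+2\beta r$ on $K$.

Theorem~\ref{thm:bate} gives a $\sqrt m$-Lipschitz map $G\colon K\to\R^m$ with $|G-F|\le\beta r$ and $\haus^n(G(A\cap K))=0$. Hence $\haus^n(G(K))=o(r^n)$ as $r\to0$. By Eilenberg's inequality there is $t\in(r/3,2r/3)$ such that the compact set $T=G(K)\cap\{y_1=t\}$ has $\haus^{n-1}(T)=o(r^{n-1})$. For small $r$, Theorem~\ref{thm:width} gives an open cover of $T$ of multiplicity at most $n-1$ by sets of diameter at most $\beta r$.

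The set $U=\{a\in B(x,r):G_1(a)<t\}$ is an open neighbourhood of $x$. Its boundary lies in $G^{-1}(T)$ and has distance at least $r/4$ from $x$. The preimages of the covering sets have diameter at most $5\beta r=\delta_0r/4$. So $\partial U$ is $\delta_0$-narrow around $\{x\}$, contrary to Corollary~\ref{cor:nonarrow}.
\end{proof}

\section{Poincar\'e inequalities on admissible spaces}\label{sec:PI}

\subsection{Pointwise inequalities}

\begin{proposition}\label{prop:point}
There is $C_0=C_0(n,L)$ such that the following hold for every Lipschitz $u$, every $x\in X$ and $5r<R$.
\begin{enumerate}
\item[(a)] $\mu\big(\{y\in B(x,r):|u(y)-u(x)|\le C_0I_ru(x)\}\big)\ge c_0r^n$.
\item[(b)] If $x$ is $r$-linked to $y$, then $|u(x)-u(y)|\le C_0\big(I_{5r}u(x)+I_{5r}u(y)\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a closed set $S$ we have $\Theta_r(S,x)\le\int_{S\cap B(x,r)}d(x,\cdot)^{1-n}\,d\haus^{n-1}$. So \eqref{eq:coarea} gives, for every Lipschitz $v$ and every $r>0$,
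\begin{equation}\label{eq:theta}
\int_\R^*\Theta_r(\{v=t\},x)\,dt\le C\,I_rv(x).
\end{equation}
Let $C_0=C/\eps_0$.

For (a), take $v=|u-u(x)|$, so that $|\nabla v|\le|\nabla u|$. If $T>C_0I_ru(x)$, then by \eqref{eq:theta} some $t\in(0,T)$ has $\Theta_r(\{v=t\},x)\le\eps_0$. Proposition~\ref{prop:sets}(a) for $E=\{v<t\}$ gives $\mu(\{v<T\}\cap B(x,r))\ge c_0r^n$. Now let $T$ decrease to $C_0I_ru(x)$.

For (b), we may assume $u(x)<u(y)$, after changing the sign of $u$. Apply Proposition~\ref{prop:sets}(b) to $E=\{u<t\}$ for each $t\in(u(x),u(y))$, and integrate using \eqref{eq:theta}.
\end{proof}

Part (a) is our substitute for the constancy theorem. It limits the number of essentially different values that a function with small gradient can take.

\begin{corollary}\label{cor:few}
Let $5r<R$, $K\ge1$ and $D>0$. If $G\subseteq B(x,Kr)$ and $I_ru\le D$ on $G$, then $u(G)$ is covered by at most $L(K+1)^n/c_0$ intervals of length $6C_0D$.
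\end{corollary}

\begin{proof}
Consider points of $G$ whose values are $3C_0D$-separated. The sets assigned to them by Proposition~\ref{prop:point}(a) are disjoint and lie in $B(x,(K+1)r)$. By (A1) there are at most $L(K+1)^n/c_0$ such points. A maximal family gives the intervals.
\end{proof}

\subsection{The exponents $p>n$ and $p=1$}

\begin{proof}[Proof of Theorem~\ref{thm:A}(iii)]
Let $p>n$ and $B=B(x,r)$ with $5r<R$. By \eqref{eq:holder}, $I_ru\le D$ on $LB$ for every
\[
D>Cr\Big(\fint_{(L+1)B}|\nabla u|^p\,d\mu\Big)^{1/p}.
\]
By (A2), $B$ lies in a connected set $G\subseteq LB$. Then $u(G)$ is an interval, and by Corollary~\ref{cor:few} its length is at most $CD$. This proves \eqref{eq:PI}, and quasiconvexity follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $V$ be open, $z\in H_n(X|V)$ and $w\in V$. Let $\zeta$ be a class as in the definition of local unique orientability at $w$. By (A3), $\zeta$ vanishes nowhere. We have $z_w=a\zeta_w$ for some $a\in\F$, and by Section~\ref{sec:lochom} the same identity holds at all nearby points. Hence the zero set of $z$ is both open and closed in $V$.

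Now let $B$ be a ball of radius $r<R/(10L)$ and let $x,y\in B$. They are joined by a path in $LB\subseteq B(x,2Lr)$, so $x$ is $2Lr$-linked to $y$. Average Proposition~\ref{prop:point}(b) over $x,y\in B$ and use \eqref{eq:fubini}. This gives \eqref{eq:PI} with $p=1$ and $\lambda=10L+1$.
\end{proof}

\begin{remark}\label{rem:GCBA}
The proof for a ball $B$ uses the hypotheses only on a fixed multiple of $B$. They hold locally, with $\F=\mathbb Q$, on the spaces of \cite[Theorem 1.3]{CMMP}. Indeed, small balls there are contractible and $\haus^n$ is locally Ahlfors regular. It is shown in \cite{CMMP} that the local orientation current has no boundary and generates the local integral $n$-cycles. Mitsuishi's comparison theorem \cite{Mi} transfers this to singular homology.
\end{remark}

\begin{example}[An admissible space without integral cycles]\label{ex:telescope}
Give the mapping cylinder of the $5$-fold covering $\mathbb S^1\to\mathbb S^1$ a polyhedral metric in which the target circle is half as long as the source circle. Let $M_k$, $k\ge0$, be a copy scaled by $2^{-k}$. Glue the target of $M_k$ to the source of $M_{k+1}$, and cap the source of $M_0$ with a disc. Let $X$ be the completion, which adds one point.

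Each tail $T_k=\overline{\bigcup_{l\ge k}M_l}$ contracts within itself by sliding along the cylinders. With self-similarity, this gives (A1) and (A2) for $n=2$. The group $H_2(X;\F_2)\cong H_2(X,T_k;\F_2)$ is generated by the sum of all $2$-cells outside $T_k$. Its generator is therefore non-zero on a dense set, hence everywhere, and $X$ is admissible.

An integral $2$-current without boundary has constant multiplicity $a_k$ on the interior of $M_k$, and $|a_{k+1}|=5|a_k|$. The area of $M_k$ is a constant times $4^{-k}$, so finiteness of mass forces the current to vanish. Thus the metric fundamental class of \cite{BMW} need not exist in the presence of branching, although Theorem~\ref{thm:A} still applies.
\end{example}

\subsection{A criterion for intermediate exponents}

Put $c_1=2^{-n-1}c_0$. We say that $u$ has \emph{spread} $\gamma>0$ on $B=B(x,r)$ if, for some $t\in\R$, both $B\cap\{u\le t\}$ and $B\cap\{u\ge t+\gamma\}$ have measure at least $c_1r^n$.

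\begin{lemma}\label{lem:spread}
Suppose that there are $\kappa,\lambda,C_1>0$ such that
\[
\gamma^pr^{n-p}\le C_1\int_{\lambda B}|\nabla u|^p\,d\mu
\]
whenever a Lipschitz function $u$ has spread $\gamma$ on a ball $B$ of radius $r<\kappa R$. Then $X$ supports a $p$-Poincar\'e inequality.
\end{lemma}

\begin{proof}
Let $B$ have radius $r<\min\{\kappa/2,1/10\}R$, and let $m$ be a median of $u$ on $2B$. Both $2B\cap\{u\le m\}$ and $2B\cap\{u\ge m\}$ have measure at least $c_1(2r)^n$. So does the set in Proposition~\ref{prop:point}(a), for any centre $y\in B$. Hence $|u(y)-m|-C_0I_ru(y)$, if positive, is a spread of $u$ on $2B$. It follows that
\[
|u(y)-m|\le C_0I_ru(y)+C\,C_1^{1/p}\,r^{1-n/p}\Big(\int_{2\lambda B}|\nabla u|^p\,d\mu\Big)^{1/p}.
\]
Integrate over $B$ and use \eqref{eq:fubini}.
\end{proof}

\section{The critical exponent}\label{sec:exp}

We equip each weak tangent $Y$ with a weak limit $\mu_Y$ of the rescaled measures. This measure has full support and satisfies $\mu_Y(B(a,s))\le Cs^n$. In particular, sets of positive $\mu_Y$-measure have Hausdorff dimension at least $n$. By Theorem~\ref{thm:A}, the weak tangents of an admissible space are uniformly quasiconvex.

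\subsection{Small separating sets are an obstruction}

This direction is the usual capacity argument, and it needs no topological hypothesis.

\begin{proposition}\label{prop:nec}
If a proper Ahlfors $n$-regular space $X$ supports a $p$-Poincar\'e inequality with $p>1$, then $p>n-\sep(X)$.
\end{proposition}

\begin{proof}
There is $q\in[1,p)$ such that $X$ and all its weak tangents support a $q$-Poincar\'e inequality. We show that $\sep(X)\ge n-q$. Suppose instead that $S$ separates a connected open subset $U$ of a weak tangent, and $\dim_HS<n-q$. Write $U\setminus S=U_1\sqcup U_2$ with $U_1,U_2$ open and non-empty. The set $S$ is null, hence nowhere dense, so some $a\in U$ lies in $\overline U_1\cap\overline U_2$. Take a ball $B$ about $a$ with $\overline{2\lambda B}\subseteq U$.

Cover the compact set $S\cap\overline{2\lambda B}$ by finitely many balls $B_j$ of radii $s_j$, with $\sum_js_j^{n-q}$ as small as we like. Put $\varphi=\max_j(1-\dist(\cdot,B_j)/s_j)_+$. Then $\int\varphi\,d\mu_Y$ and $\int|\nabla\varphi|^q\,d\mu_Y$ are arbitrarily small. Let $\chi$ be a Lipschitz cutoff that equals $1$ on $\lambda B$ and is supported in $2\lambda B$. The function $u=\chi(1-\varphi)\mathbf 1_{U_1}$ is Lipschitz, and $|\nabla u|\le|\nabla\varphi|$ on $\lambda B$. In the limit, \eqref{eq:PI} shows that $\mathbf 1_{U_1}$ is almost everywhere constant on $B$, which is false.
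\end{proof}

\subsection{There is no other obstruction}

Fix $\Lambda\ge4$, depending only on $n$ and $L$, such that in every weak tangent each ball $\overline B(y,1)$ lies in one component of $B(y,\Lambda-2)$. The next lemma says that a spread which the gradient does not account for must reappear on many smaller balls. The use of compactness to turn dimensions of weak tangents into covering estimates is in the spirit of Furstenberg's microsets \cite{Fu}.

\begin{lemma}\label{lem:branch}
Let $p>n-\sep(X)$ and $p\ge1$. There is $\eta>0$, depending on $X$ and $p$, with the following property. Suppose that a Lipschitz function $u$ has spread $\gamma$ on a ball $B$ of radius $r<R/5$, and that
\begin{equation}\label{eq:small}
\int_{\Lambda B}|\nabla u|\,d\mu\le\eta\,\gamma\, r^{n-1}.
\end{equation}
Then there are finitely many balls $B_j$, of radii $r_j\le r$, on which $u$ has spreads $\gamma_j$, such that the balls $\Lambda B_j$ are disjoint subsets of $\Lambda B$ and
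\[
\sum_j\gamma_j^pr_j^{n-p}\ge2\gamma^pr^{n-p}.
\]
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $\eta_i\to0$. Rescale so that the ball is $B(x_i,1)$, in a space $X_i$ with Hausdorff measure $\mu_i$, and so that $\gamma=1$ and $t=0$. Truncate the function to obtain $u_i\colon X_i\to[0,1]$. This does not increase the slope, and every spread of $u_i$ is a spread of the untruncated function.

After passing to a subsequence, $(X_i,x_i,\mu_i)$ converges to a weak tangent $(Y,y,\mu_Y)$ inside a common proper space. We may also assume that the measures $\nu_i=(\mathrm{id},u_i)_\#\mu_i$ converge weakly to a measure $\nu$ on $Y\times[0,1]$, with first marginal $\mu_Y$. Then
\begin{equation}\label{eq:ends}
\nu(\overline B(y,1)\times\{0\})\ge c_1,\qquad\nu(\overline B(y,1)\times\{1\})\ge c_1 .
\end{equation}

\emph{Step 1: finitely many levels.} Put $V=B(y,\Lambda-2)$. We claim that
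\begin{equation}\label{eq:level}
\nu(\overline B(a,s)\times\{t\})\ge c_0s^n\quad\text{if }(a,t)\in\spt\nu,\ a\in V,\ 0<s\le1.
\end{equation}
By \eqref{eq:fubini} and \eqref{eq:small}, $\int_{B(x_i,\Lambda-1)}I_1u_i\,d\mu_i\to0$. On the other hand, the $\nu_i$-measure of each neighbourhood of $(a,t)$ has positive lower limit. So there are $a_i\in X_i$ with $a_i\to a$, $u_i(a_i)\to t$ and $I_1u_i(a_i)\to0$. Applying Proposition~\ref{prop:point}(a) at $a_i$ and passing to the limit gives \eqref{eq:level}.

Taking $s=1$, we see that only finitely many levels $t$, say $N$, occur in $\spt\nu$ over $V$. By \eqref{eq:ends} they include $0$ and $1$. Choose consecutive levels $t^-<t^+$ with $t^+-t^-\ge1/N$. Let $F^-$ and $F^+$ be the sets of those $a\in V$ over which $\spt\nu$ has a level $t\le t^-$, respectively $t\ge t^+$. They are closed in $V$. They cover $V$ because $\mu_Y$ has full support.

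\emph{Step 2: the interface is large.} Let $U$ be the component of $V$ that contains $\overline B(y,1)$. It is open, since $Y$ is quasiconvex. Let $S=U\cap F^-\cap F^+$. Then $U\setminus S$ is the disjoint union of the open sets $U\setminus F^-$ and $U\setminus F^+$. If both are non-empty, then $\dim_HS\ge\sep(X)$. Otherwise $S$ equals $U\cap F^-$ or $U\cap F^+$, and has positive $\mu_Y$-measure by \eqref{eq:ends}.

In both cases $S\neq\emptyset$ and $\dim_HS>n-p$. Hausdorff dimension is at most upper box dimension. Hence there are $\delta<1/\Lambda$ and $3\Lambda\delta$-separated points $a^1,\dots,a^m\in S$ with
\begin{equation}\label{eq:count}
m\,\delta^{n-p}(2N)^{-p}\ge2 .
\end{equation}

\emph{Step 3: back to $X_i$.} Choose $a^j_i\in X_i$ converging to $a^j$. Apply \eqref{eq:level} with $s=\delta/2$ to a lower and an upper level over $a^j$. For large $i$, the ball $B(a_i^j,\delta)$ then meets each of the sets
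\[
\{u_i\le t^-+1/(4N)\},\qquad\{u_i\ge t^+-1/(4N)\}
\]
in measure at least $c_1\delta^n$. So $u_i$ has spread $1/(2N)$ on this ball. For large $i$ the balls $B(a_i^j,\Lambda\delta)$ are disjoint and lie in $B(x_i,\Lambda)$. By \eqref{eq:count}, $u_i$ is not a counterexample.
\end{proof}

\begin{proposition}\label{prop:suff}
If $p>n-\sep(X)$ and $p\ge1$, then $X$ supports a $p$-Poincar\'e inequality.
\end{proposition}

\begin{proof}
If \eqref{eq:small} fails, H\"older's inequality gives $\gamma^pr^{n-p}\le C_1\int_{\Lambda B}|\nabla u|^p\,d\mu$, where $C_1=C\eta^{-p}$. Fix a Lipschitz function $u$. Let $M\ge0$ be the least number such that
\begin{equation}\label{eq:M}
\gamma^pr^{n-p}\le C_1\int_{\Lambda B}|\nabla u|^p\,d\mu+M\mu(\Lambda B)
\end{equation}
for all balls $B$ of radius $r<R/5$ and all spreads $\gamma$ of $u$ on $B$. It is finite, because $\gamma\le2r\operatorname{Lip}(u)$ and $\mu(\Lambda B)\ge c_0r^n$.

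If \eqref{eq:small} holds, sum \eqref{eq:M} over the balls of Lemma~\ref{lem:branch}. This gives \eqref{eq:M} for $B$ with $M/2$ in place of $M$. If \eqref{eq:small} fails, then \eqref{eq:M} holds for $B$ without the last term. Hence $M\le M/2$, so $M=0$, and Lemma~\ref{lem:spread} applies.
\end{proof}

\subsection{The gap between zero and one}

We first recall why weak tangents are locally simply connected; the argument is that of Petersen \cite{Pe}. Let $\ell$ be a loop in a small ball $B(a,s)\subseteq Y$. Approximate it by a loop in $X_i$, contract that loop using (A2), and triangulate the disc finely. Then move the vertices back to $Y$ and join them by short paths. This extends $\ell$ to the $1$-skeleton of an arbitrarily fine triangulation, with values in $B(a,3Ls)$, so that the boundary of each triangle has image of diameter less than $s/2$. Repeating the construction in each triangle gives, in the limit, a continuous filling of $\ell$ in $B(a,Cs)$.

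\begin{proposition}\label{prop:gap}
If a weak tangent $Y$ of an admissible space has no local cut point, then every set that locally separates $Y$ has Hausdorff dimension at least $1$.
\end{proposition}

\begin{proof}
Let $U\subseteq Y$ be open and connected, and let $S$ be closed in $U$ with $\dim_HS<1$. Then $S$ is locally compact and totally disconnected, so it has a basis of compact open sets.

We claim that $H_1(U,U\setminus\{w\})=0$ for each $w\in S$. Choose a connected open neighbourhood $W\subseteq U$ of $w$ for which $H_1(W)\to H_1(U)$ vanishes. Since $W\setminus\{w\}$ is path connected, the map
\[
H_1(W)\to H_1(W,W\setminus\{w\})\cong H_1(U,U\setminus\{w\})
\]
is onto. It factors through $H_1(U)$, which proves the claim.

Let $\gamma$ be a path in $U$ with endpoints in $U\setminus S$. By the claim and compactness of chains, each $w\in S$ has a compact open neighbourhood $S_w$ in $S$ with $[\gamma]=0$ in $H_1(U,U\setminus S_w)$. Finitely many of these cover the part of $S$ met by $\gamma$. After making them disjoint and adding the rest of $S$, we obtain a finite partition of $S$ into sets $S_k$, closed in $U$, with $[\gamma]=0$ in each $H_1(U,U\setminus S_k)$. By the relative Mayer--Vietoris sequence,
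\[
H_1(U,U\setminus S)\cong\bigoplus_kH_1(U,U\setminus S_k).
\]
So $[\gamma]=0$ in this group, and the endpoints of $\gamma$ lie in the same component of $U\setminus S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The equivalence follows from Propositions~\ref{prop:nec} and~\ref{prop:suff}. Almost every small sphere about a point of $X$ has finite $\haus^{n-1}$-measure and separates $X$, so $\sep(X)\le n-1$. A local cut point in a weak tangent gives $\sep(X)=0$. If there is none, then $\sep(X)\ge1$ by Proposition~\ref{prop:gap}.
\end{proof}

\section{Semmes metrics on polyhedra}\label{sec:poly}

In this section $P$ is a connected finite complex of pure dimension $n$, and $\tau^\circ$ denotes the relative interior of a simplex $\tau$.

\subsection{Complexes without local cut points}

\begin{proof}[Proof of Theorem~\ref{thm:D}(ii)]
Let $X$ be $P$ with a Semmes metric. A cycle in which an $n$-simplex $\Delta$ occurs is non-zero at each point of $\Delta^\circ$, hence of $\Delta$. So $X$ is admissible. If $P$ has a local cut point, Theorem~\ref{thm:C} rules out the $n$-Poincar\'e inequality. Assume that it has none, and let $p>n-1$. We verify the hypothesis of Lemma~\ref{lem:spread}.

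Let $u$ be Lipschitz and $B=B(x,r)$. Put
\[
B_1=LB,\qquad B_2=(L+2)B,\qquad B_3=(L+4)B,
\]
and let $r'=2(L+4)r$ and $\lambda=11(L+4)$. We take $r$ so small that $5r'<R$ and that every simplex of positive dimension has diameter greater than $r'$. Let $\tau$ be such a simplex and $k\in\{1,2\}$. Each component of $\tau^\circ\cap B_{k+1}$ then has a limit point outside $B_{k+1}$. Consequently,
\begin{equation}\label{eq:long}
\text{a component of }\tau^\circ\cap B_{k+1}\text{ that meets }B_k\text{ has diameter at least }r .
\end{equation}

\emph{Step 1: good points.} Call $y\in B_3$ \emph{good} if
\[
\int_{B(y,s)}|\nabla u|^p\,d\mu\le M\,\frac sr\int_{\lambda B}|\nabla u|^p\,d\mu\qquad\text{for all }0<s\le5r'.
\]
By the $5r$-covering lemma, the remaining points of $B_3$ are covered by balls whose radii sum to at most $5r/M$. Fix $M=M(n,L)$ so large that these points form a set of measure less than $c_1r^n$ which contains no connected set of diameter at least $r$. Since $p>n-1$, the series in \eqref{eq:holder} converges geometrically at good points. Thus $I_{5r'}u\le D$ at every good point, for every
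\[
D>Cr^{1-n/p}\Big(\int_{\lambda B}|\nabla u|^p\,d\mu\Big)^{1/p}.
\]
It suffices to show that the oscillation of $u$ over the good points of $B$ is at most $C'D$, with $C'=C'(n,L)$.

Suppose not. If $C'$ is large, Corollary~\ref{cor:few} gives $t\in\R$ such that $|u-t|>2C_0D$ at all good points, while $u-t$ takes both signs at good points of $B$. Give each good point the sign of $u-t$. By Proposition~\ref{prop:point}(b), if one good point is $r'$-linked to another, then they have the same sign.

\emph{Step 2: sheets.} A \emph{sheet} is a component of $\Delta^\circ\cap B_3$ that meets $B_2$, where $\Delta$ is an $n$-simplex. By \eqref{eq:long}, each sheet $\Sigma$ contains a good point $y$. We have $B_3\subseteq B(y,r')$. By Section~\ref{sec:lochom}, a class in $H_n(X|B(y,r'))$ that is non-zero at $y$ is non-zero on $\Sigma$, hence on $\overline\Sigma\cap B_3$. So $y$ is $r'$-linked to every point of $\overline\Sigma\cap B_3$. All good points of $\overline\Sigma$ therefore have the same sign, which we call the sign of $\Sigma$.

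Let $F^\pm$ be the set of points of $B_2$ that lie in the closure of a sheet of sign $\pm$. No good point belongs to $F^+\cap F^-$.

\emph{Step 3: the interface contains a long connected set.} Embed $P$ linearly in a Euclidean space. Given $w\in B_2$, let $W\subseteq B_2$ be the intersection of $P$ with a Euclidean ball about $w$ that meets only simplices containing $w$. For each $n$-simplex $\Delta\ni w$, the convex set $\Delta^\circ\cap W$ lies in a single sheet. So $F^\pm\cap W$ is the union of those sets $\Delta\cap W$ for which this sheet has sign $\pm$. It follows that $F^+$ and $F^-$ are closed in $B_2$ and cover it. It also follows that $F^\pm\cap\tau^\circ$ is open and closed in $\tau^\circ\cap B_2$ for each simplex $\tau$.

Both $F^+$ and $F^-$ meet $B$, and $B$ lies in a connected subset of $B_1$. So there is $w\in F^+\cap F^-\cap B_1$. Take $W\subseteq B_1$ as above. The set $W\setminus\{w\}$ is connected, meets both $F^+$ and $F^-$, and contains no vertex. Hence we may assume that $w\in\tau^\circ$ with $\dim\tau\ge1$. The component of $\tau^\circ\cap B_2$ through $w$ then lies in $F^+\cap F^-$. By \eqref{eq:long} it contains a good point, a contradiction.
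\end{proof}

\subsection{Degenerating a wall}

\begin{lemma}\label{lem:cusp}
Let $n\ge3$, and suppose that an $(n-1)$-simplex $\tau$ of $P$ lies in exactly $k\neq2$ simplices of dimension $n$. Then $P$ has a Semmes metric with $\sep\le1$. This metric supports no $p$-Poincar\'e inequality with $p\le n-1$.
\end{lemma}

\begin{proof}
Write points of $\R^n$ as $(x',x_n)$. If $k\ge3$, let
\[
Q=(-1,1)^n,\qquad H=\R^n,\qquad m=k-1.
\]
If $k=1$, let
\[
Q=[0,1)\times(-1,1)^{n-1},\qquad H=\{x_1=0\},\qquad m=2.
\]
For continuous $\varphi\colon\R^{n-1}\to[0,1/2]$, let $M_\varphi$ be the length space obtained by gluing $m$ copies of $Q$ along
\[
\Omega_\varphi=Q\cap H\cap\{x_n\ge\varphi(x')\}.
\]
In both cases $M_0$ is bi-Lipschitz to a neighbourhood in $P$ of a point of $\tau^\circ$.

Choose $\varphi$ supported in $\{|x'|\le1/2\}$, smooth away from $0$, and equal to $|x'|^{1/2}$ near $0$. Stretching vertical segments gives a homeomorphism $M_0\to M_\varphi$ that is the identity outside a compact set. Replacing $M_0$ by $M_\varphi$ therefore gives a new metric on $P$, which is Ahlfors $n$-regular. Every point other than the origin $o$ has a neighbourhood that is bi-Lipschitz to an open subset of the original complex. By compactness, it remains to check (A2) for small balls $B(a,r)$ near $o$.

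Let $q\colon M_\varphi\to Q$ be the projection. Let $K$ be the intersection of $Q$ with the closed coordinate cube of side $2r$ centred at $q(a)$. If $K$ misses $\Omega_\varphi$, then $B(a,r)$ is a convex subset of one copy of $Q$. Otherwise
\[
B(a,r)\subseteq q^{-1}(K)\subseteq B(a,5\sqrt n\,r),
\]
and we contract $q^{-1}(K)$ as follows. First raise $x_n$ up to the top face of $K$. This face meets $\Omega_\varphi$ in a non-empty convex set, and we then contract the face linearly to a point of that set. Both homotopies preserve $K\cap\Omega_\varphi$, so they lift to $q^{-1}(K)$.

The blow-up of $M_\varphi$ at $o$ consists of $m\ge2$ copies of $\R^n$, or of a half-space, glued along a ray. The ray separates this space, so $\sep\le1$. The last assertion follows from Proposition~\ref{prop:nec} with $p=n-1$ and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(i)]
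Let $P$ be a normal pseudomanifold and take $\F=\F_2$. The sum $\zeta$ of all $n$-simplices is a cycle. By induction on the codimension of a simplex $\tau$, any two $n$-simplices containing $\tau$ are joined by a chain of $n$-simplices containing $\tau$ in which consecutive members share an $(n-1)$-face. Hence $\zeta_y$ spans $H_n(P|\{y\})$ for every $y\in P$, and Theorem~\ref{thm:B} applies to every Semmes metric.

Conversely, suppose that $P$ is not a normal pseudomanifold. If some $(n-1)$-simplex does not lie in exactly two $n$-simplices, Lemma~\ref{lem:cusp} gives a Semmes metric without a $1$-Poincar\'e inequality. Otherwise, some simplex $\tau$ of dimension at most $n-2$ has disconnected link. Then $\tau^\circ$ separates its open star, so the simplicial metric has $\sep\le n-2$. By Proposition~\ref{prop:nec} it supports no $2$-Poincar\'e inequality, and hence no $1$-Poincar\'e inequality.
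\end{proof}

\begin{thebibliography}{99}
\bibitem{BMW} G.~Basso, D.~Marti and S.~Wenger, \emph{Geometric and analytic structures on metric spaces homeomorphic to a manifold}, arXiv:2303.13490.
\bibitem{Ba} D.~Bate, \emph{Purely unrectifiable metric spaces and perturbations of Lipschitz functions}, Acta Math. 224 (2020).
\bibitem{CC} E.~Caputo and N.~Cavallucci, \emph{Poincar\'e inequality and energy of separating sets}, arXiv:2401.02762.
\bibitem{CMMP} N.~Cavallucci, D.~Marti, A.~Mondino and R.~Perales, \emph{Orientability of metric manifolds and metric spaces with curvature bounds}, arXiv:2610.03968.
\bibitem{Ch} J.~Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).
\bibitem{CMS} A.~Cucinotta, M.~Magnabosco and D.~Semola, \emph{New topological restrictions for spaces with nonnegative Ricci curvature}, arXiv:2601.14231.
\bibitem{Da} G.~C.~David, \emph{Bi-Lipschitz pieces between manifolds}, Rev. Mat. Iberoam. 32 (2016).
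\bibitem{EH} B.~Esmayli and P.~Haj{\l}asz, \emph{The coarea inequality}, Ann. Fenn. Math. 46 (2021).
\bibitem{Fu} H.~Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{Gr} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).
\bibitem{Gu} L.~Guth, \emph{Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. 9 (2017).
\bibitem{HH} B.~Hanson and J.~Heinonen, \emph{An $n$-dimensional space that admits a Poincar\'e inequality but has no manifold points}, Proc. Amer. Math. Soc. 128 (2000).
\bibitem{HK} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998).
\bibitem{HKST} J.~Heinonen, P.~Koskela, N.~Shanmugalingam and J.~T.~Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge University Press, 2015.
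\bibitem{Ke} S.~Keith, \emph{Modulus and the Poincar\'e inequality on metric measure spaces}, Math. Z. 245 (2003).
\bibitem{KZ} S.~Keith and X.~Zhong, \emph{The Poincar\'e inequality is an open ended condition}, Ann. of Math. 167 (2008).
\bibitem{Ki} K.~Kinneberg, \emph{Lower bounds for codimension-one measure in metric manifolds}, arXiv:1602.06440.
\bibitem{LLNR} Y.~Liokumovich, B.~Lishak, A.~Nabutovsky and R.~Rotman, \emph{Filling metric spaces}, arXiv:1905.06522.
\bibitem{Mi} A.~Mitsuishi, \emph{The coincidence of the homologies of integral currents and of integral singular chains, via cosheaves}, Math. Z. 292 (2019).
\bibitem{Pa} P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30 (2020).
\bibitem{Pe} P.~Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. 31 (1990).
\bibitem{Se} S.~Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. (N.S.) 2 (1996).
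\end{thebibliography}

\end{document}
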